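# Smoothed correlations of levels, velocities and matrix elements in the two-dimensional Anderson model on all mesoscopic scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the universal formulae for smoothed spectral correlations in the two-dimensional Anderson model with weak Gaussian disorder. The system is a torus threaded by Aharonov–Bohm fluxes, and its side is an arbitrary fixed multiple of the mean free path. The densities of states, of level velocities and of diagonal matrix elements are shown to be jointly Gaussian in the limit of large size. We obtain their covariance at different energies and fluxes, including the GOE to GUE transition, with no fitted constants. The broadening may be any power of the conductance strictly between the level spacing and the Thouless energy. We also bound individual velocities and matrix elements at the predicted rate.

## I. Introduction

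In a disordered metal, random matrix theory is expected to describe energy scales between the mean level spacing $\Delta$ and the Thouless energy $g\Delta$. Level correlations in this range were derived diagrammatically in [2], and their parametric versions in [3]. Semiclassical and Brownian-motion formulae for smoothed velocities and matrix elements appear in [4,5]. The orthogonal–unitary crossover was treated with the $\sigma$ model in [6].

Uski, Mehlig, Römer and Schreiber [1] worked out the Gaussian-smoothed correlators of all three densities in the diagonal approximation. They compared them with diagonalizations of a $27\times27$ Anderson model, fitting the diffusion constant and the matrix element variance. They expected the formulae to hold for broadenings between $\Delta$ and $g\Delta$.

Rigorous fluctuation results are available for other models. Erdős and Knowles treated the level density of band matrices [7]. Cipolloni, Erdős and Schröder treated observables of Wigner matrices on all mesoscopic scales [8]. Moy treated level counts of random covers and of randomly perturbed Anosov systems, the latter within a logarithmic factor of the classical scale [9].

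For the Anderson model itself, Black, Drogin and Hernández proved diffusion somewhat beyond the scattering time in dimensions $d\ge2$ [10]. Yang and Yin, building on [11], proved a local law, quantum unique ergodicity and GOE statistics on tori in $d\ge3$ [12]. To our knowledge, the velocity and matrix element correlators have not been established for the Anderson model in any dimension.

In this paper we establish them in two dimensions, jointly with the density of states and with their full flux dependence. We work in the kinetic regime, where the size is comparable to the mean free path. By a golden-rule estimate, the samples in [1] are two to four mean free paths wide.

We switch on the disorder as a Brownian motion and move the spectral parameter along a characteristic. This method is due to [13], and was developed for band matrices in [14] and for the Anderson model in [11,12]. The fourth moments of resolvent rows are used in [10–12], and Schatten norms in [14]. Two further steps are needed here. The first is a pairing identity that replaces the diagonal approximation. The second is a bound on observables in narrow energy windows, which allows us to differentiate that identity.

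Sec. II states the result and Sec. III sets up the flow. Sec. IV treats matrix elements, Sec. V the parametric dependence, and Sec. VI the distributions. Sec. VII gives explicit formulae for the GOE to GUE transition, and Sec. VIII concludes.

## II. The 2D Anderson model and its smoothed densities

On $(\mathbb Z/L\mathbb Z)^2$, with $N=L^2$ sites, let $H(\theta)=H_0(\theta)+V$. Here $H_0(\theta)$ is the Fourier multiplier $e(k+\theta/L)$, with $e(k)=-2\cos k_1-2\cos k_2$ and $\theta=2\pi\phi/\phi_0\in\mathbb R^2$. The site energies $V_x$ are independent centered Gaussians of variance $t_*=\gamma/L$, with $\gamma>0$ fixed.

We use the observables $1$, $J_i=L\,\partial_{\theta_i}H_0$ and $A=\alpha(x/L)$. The function $\alpha=\sum_{j\ne0}\alpha_je^{2\pi ij\cdot x}$ is a fixed nonzero real trigonometric polynomial. With $\delta_\eta$ the Gaussian of standard deviation $\eta$, put
$$d_P(E',\theta)=\operatorname{Tr}P\,\delta_\eta\big(E'-H(\theta)\big),\qquad \tilde d_P=d_P-\mathbb E\,d_P .$$
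For $P=1,J_i,A$ these are the three densities of [1].

Fix $E\in(-4,4)\setminus\{0\}$. Let $m=\int(e(k)-E-i0)^{-1}d^2k/(2\pi)^2$ and $\mu=\operatorname{Im}m>0$. Let $v=\nabla e$, and let $\langle\cdot\rangle_F$ be the average with weight $\delta(e(k)-E)$. Define
$$\tau=\frac1{2\mu t_*},\qquad D=\tau\langle v_1^2\rangle_F,\qquad D_A=\tau\sum_j\frac{|\alpha_j|^2b_j}{1-b_j},\qquad b_j=\Big\langle\frac1{1+(2\pi\tau\, v\cdot j/L)^2}\Big\rangle_F. \tag{1}$$
Then $\Delta=\pi/\mu N$, while $\tau$, $D$, $D_A$ and $g$ are all of order $L$.

Fix $\theta_*$, and put $\beta=1$ if $\theta_*\in\pi\mathbb Z^2$ and $\beta=2$ otherwise. For $y=(y_0,\mathbf y)\in\mathbb R\times\mathbb R^2$, evaluate the densities at energy $E-\eta y_0$ and flux $\theta_*+L\sqrt{\eta/D}\,\mathbf y$. Normalize them as
$$\xi_0=\eta\,\tilde d_1,\qquad \xi_i=\sqrt{\eta/D}\;\tilde d_{J_i}\ \ (i=1,2),\qquad \xi_3=\sqrt{\eta/D_A}\;\tilde d_A .$$

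**Theorem.** *Fix $0<\delta<1/2$, and let $L\to\infty$ with $L^{-2+\delta}\le\eta\le L^{-1-\delta}$.*

*(a) The fields $\xi_i(y)$ converge to a centered Gaussian field, in finite-dimensional distributions and in all moments. The covariance of $\xi_i(y)$ and $\xi_j(y')$ is $\partial_{y_i}\partial_{y'_j}\mathcal K$ at $y_3=y_3'=0$, where*
$$\mathcal K=\frac1{2\pi^2}\int_0^\infty\frac{du}u\,e^{-u^2}\Big\{\cos[(y_0-y_0')u]\,e^{-u(y_3-y_3')^2}\Big[e^{-u|\mathbf y-\mathbf y'|^2}+\big(\tfrac2\beta-1\big)e^{-u|\mathbf y+\mathbf y'|^2}\Big]-\tfrac2\beta\Big\}. \tag{2}$$

*(b) Let $\mathsf E_\eta$ be the spectral projection of $H(\theta_*)$ on $[E-\eta,E+\eta]$, and let $P\in\{J_1,J_2,A\}$. For every $\varepsilon>0$, $\|\mathsf E_\eta P\,\mathsf E_\eta\|\le L^\varepsilon\sqrt{L\eta}$, except with probability smaller than any power of $L$.*

At the smallest $\eta$, part (b) bounds every matrix element in the window by $g^{-1/2+\delta}$. The predicted size is $g^{-1/2}$.

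## III. The flow approach to universal correlations

### A. The flow

We write $X\prec Y$ if, for every $\varepsilon>0$, $|X|\le L^\varepsilon Y$ except with probability smaller than any power of $L$. Such bounds are uniform in time and in parameters. All quantities are polynomially Lipschitz in the parameters, so it suffices to treat fixed ones.

We use $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for Schatten or $\ell^p$ norms, and $\langle X\rangle=\operatorname{Tr}X/N$. Constants $c>0$ do not depend on $L$ or $\varepsilon$.

Let $V_x(t)$, $0\le t\le t_*$, be independent Brownian motions. A *label* $a$ consists of an operator $K=H_0(\theta)+sP$ and a complex number $\zeta$, where

- $\theta$ is bounded and $P\in\{\pm J_1,\pm J_2,A\}$;
- $|s|\le L^{-1-\varepsilon_0}$ for some fixed $\varepsilon_0>0$;
- $|\operatorname{Re}\zeta-E|\lesssim1/L$ and $\mu t_*/2\le|\operatorname{Im}\zeta|\le2$.

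It is *kinetic* if $|\operatorname{Im}\zeta|\le4\mu t_*$. Put
$$z_t=\zeta-tm,\qquad G=(K+V(t)-z_t)^{-1},\qquad r_x=G_{xx}-m,$$
with $\bar m$ in place of $m$ in the lower half-plane. The adjoint $a^*$ and the transpose $a^T$ are again labels. Transposition reverses $\theta$ and $J_i$.

The flow is run while $\eta_t=|\operatorname{Im}z_t|\ge L^{-2+\delta}/2$. We abbreviate
$$w_t=L\eta_t,\qquad n_t=N\eta_t,\qquad \nu_t=n_t^{-1}+\eta_t,\qquad M=G|_{t=0}.$$
For kinetic labels $\nu_t\asymp n_t^{-1}$. Identifying vectors with diagonal matrices, Itô's formula and the Ward identity give
$$dG=-G\,dV\,G+GrG\,dt,\qquad \sum_y|G_{xy}|^2=\sum_y|G_{yx}|^2\le\frac{\mu+\|r\|_\infty}{\eta_t}. \tag{3}$$

We use the matrix Freedman inequality [15]. Let $Z_x$ be adapted matrices of polynomial size, and suppose that $\int\sum_xZ_xZ_x^*dt$ and $\int\sum_xZ_x^*Z_xdt$ have norm at most $b^2$. Then $\sup_t\|\int\sum_xZ_xdV_x\|\prec b$. We apply this on *dyadic intervals*, on which $\eta_t$ changes by a factor 2.

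**Lemma 1.** *Let $\Lambda_t$ be deterministic, nondecreasing and of constant order on dyadic intervals. Let $I\ge0$ be a possibly stopped Itô process with $I\prec\Lambda$ initially. Suppose its drift is at most $q$ and its quadratic variation rate at most $Iq$, where*
$$q=\kappa_tI+O_\prec\big(\eta_t^{-1}(\Lambda+\Lambda^\vartheta I^{1-\vartheta})\big).$$
*Here $\vartheta\in(0,1]$ is fixed, and $\kappa_t$ is deterministic with $\int\kappa_t\,dt\lesssim1$. Then $I\prec\Lambda$.*

*Proof.* Stop also when a hypothesis fails by a factor $L^\varepsilon$, or when $I$ reaches $L^{\varepsilon'}\Lambda$. By Itô's formula and Hölder's inequality, $Y=\mathbb EI^k$ satisfies
$$\dot Y\lesssim\kappa_tY+L^\varepsilon\eta_t^{-1}\big(\Lambda Y^{1-1/k}+\Lambda^\vartheta Y^{1-\vartheta/k}\big).$$
Hence $Y^{1/k}\lesssim L^{2\varepsilon/\vartheta}\Lambda$. Apply Markov's inequality at the ends of the dyadic intervals, with $\varepsilon\ll\varepsilon'$ and $k$ large. ∎

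### B. The clean torus

**Lemma 2.** *(a) $|M_{xy}|\prec(1+|x-y|)^{-1/2}$ and $|M_{xx}-m|\prec L^{-1/2}+\eta_0$. For kinetic labels, $|\langle J_iM\rangle|+|\langle AM\rangle|\prec L^{-1/2}$.*

*(b) For kinetic $\zeta,\zeta'$, smooth periodic $\varphi$ and $q\in[-\pi,\pi]^2$, let*
$$\mathcal B(q)=\frac1N\sum_k\frac{\varphi(k)}{(e(k+q)-\zeta)(e(k)-\zeta')},$$
*summed over a shifted momentum lattice. If $\operatorname{Im}\zeta>0>\operatorname{Im}\zeta'$ and $|q|\le L^{-9/10}$, then*
$$\mathcal B(q)=2i\mu\Big\langle\frac{\varphi}{\zeta-\zeta'-v\cdot q}\Big\rangle_F+O(L^{1-c}).$$
*If $\zeta,\zeta'$ lie in the same half-plane, or $|q|>L^{-9/10}$, then $\mathcal B(q)=O(L^{1-c})$.*

*Proof.* The level curves of $e$ near $E$ are smooth and have nonzero curvature. By van der Corput's lemma, the integral of $e^{ik\cdot x}$ times an amplitude over such a curve is $O((1+|x|)^{-1/2})$ times the supremum plus the total variation of the amplitude. All symbols below are analytic in a strip of width $c/L$, so their kernels are negligible for $|x|>L^{1+\varepsilon}$.

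(a) Expand $M$ in $sP$, to an order at which the remainder is negligible. The term of order $l$ is $s^l$ times a finite sum of plane waves multiplied by Fourier multipliers
$$\varphi(k)\prod_{i=0}^l(e(k+q_i)-\zeta)^{-1},\qquad q_i=O(1/L).$$
Integrating first along level curves bounds the kernel on $\mathbb Z^2$ by $O_\prec(L^l(1+|x|)^{-1/2})$. At $x=0$, the contour shift $k\to k\mp ic\,v(k)$ shows that the kernel is $O(1)$. For $l=0$ its value there is $m+O(|\zeta-E|)$ if $\varphi=1$, and zero if $\varphi=v_i$. Summing over periodic images gives (a), since $\alpha$ has mean zero.

(b) Apply Poisson summation. On a level curve, $e(k+q)$ is algebraic and so has boundedly many intervals of monotonicity. Thus $(e(k+q)-\zeta)^{-1}$ has total variation $O(L)$, and the nonzero Poisson terms sum to $O_\prec(L^{1/2})$. It remains to evaluate the integral over $k$.

Let $|q|\le L^{-9/10}$. Restrict to $|e-E|\le L^{-1/2}$, linearize in $q$, and freeze $\varphi$, $v$ and the Jacobian on the Fermi curve. The error is $O(L^{3/5})$. The integral over $e$ is then done by residues.

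For $q$ near $(\pi,\pi)$ the two singular sets are disjoint, because $E\ne0$. For the remaining $q$, consider the functions $[e(k+q)-e(k)]/|q|$ on level curves, together with their limits as $q\to0$. They form a compact analytic family. None is constant, since level curves are centered at $0$ or $(\pi,\pi)$. Each therefore lies within $u$ of any given value only on a set of length $O(u^{c})$. The integral is $O_\prec(L(L|q|)^{-c})$. ∎

### C. Diffuson and Cooperon

For two labels with the same $\eta_t$, define the diffuson $T^{ab}_{xy}=G^a_{xy}G^b_{yx}$. The Cooperon is $T^{ab^T}$.

Call a kinetic pair *resonant* if its labels lie in opposite half-planes and, after a gauge transformation, $|\theta^a-\theta^b|\le c_0$. The constant $c_0$ is small; for $\beta=2$ it is less than half the distance from $2\theta_*$ to $2\pi\mathbb Z^2$. For resonant pairs let $\Pi$ be the projection on constant vectors. Otherwise let $\Pi=0$. Put $f^{ab}=\operatorname{Tr}\Pi T^{ab}$, which equals $\langle G^aG^b\rangle$ in the resonant case.

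Let $\hat T$ be the value of $(1-\Pi)T(1-\Pi)$ at $t=0$ and $s^a=s^b=0$. It is a convolution. By Lemma 2(b), $\|\hat T\|\le(1-c)\mu/\eta_0$, because $v\cdot q$ varies by at least $c/L$ along the Fermi curve in each remaining mode. Since $t\le\eta_0/\mu$,
$$\Theta_t=\hat T(1-t\hat T)^{-1}\quad\text{satisfies}\quad \dot\Theta=\Theta^2,\qquad \|\Theta_t\|\lesssim L .$$
Set $\varsigma=L(|s^a|+|s^b|)$ and $\chi_t=w_t+n_t^{-1/4}+\varsigma$.

**Proposition 3.** *Every label satisfies $\|r\|_\infty\prec\nu_t^{1/2}$. For kinetic labels and pairs,*
$$|G_{xy}-M_{xy}|\prec n_t^{-1/2},\qquad \sum_y\big(|G_{xy}|^4+|G_{yx}|^4\big)\prec\frac1{N\eta_t^2}, \tag{4}$$
$$\|T-f\Pi-\Theta_t\|\prec\frac{\varsigma+n_t^{-1/4}}{\eta_t},\qquad f_t=f_0+\int_0^tf^2\,du+O_\prec\Big(\frac{\chi_t}{\eta_t}\Big). \tag{5}$$
*In particular $\|T-f\Pi\|\prec\chi_t/\eta_t$.*

*Proof.* If $\eta_0\ge L^{-1/8}$, then $\|G-M\|\prec L^{-1/2}\eta_0^{-2}$, and Lemma 2 suffices. Otherwise $\nu_t\le L^{-c}$.

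Put $\Lambda=\nu_t/\eta_t$, and choose $\varepsilon\ll\varepsilon_1\ll\min(\delta,\varepsilon_0)$. Stop the flow when one of the following fails:
$$\|r\|_\infty\le L^\varepsilon\nu_t^{1/2},\qquad \sum_y\big(|G_{xy}|^4+|G_{yx}|^4\big)\le L^\varepsilon\Lambda,\qquad \|T-f\Pi-\Theta_t\|\le\frac{L^{-\varepsilon_1}}{\eta_t}.$$
The last condition is imposed for $(a,b)$, and for each label paired with itself and with its adjoint. It is omitted for non-kinetic labels, where we take $\Pi=0$.

Before stopping, (3) and Schur's test give $\|T\|_{p\to p}\le(\mu+L^{-c})/\eta_t$ for all $p$. Also $\|T-f\Pi\|\le\kappa_t:=CL+L^{-\varepsilon_1}/\eta_t$, and $\int\kappa_t\,dt\lesssim1$. We now improve each condition.

*Fourth moments.* Fix $y$, and let $\rho_x=|G_{xy}|^2$, $I=\|\rho\|_2^2$ and $T=T^{aa^*}$. By (3) and Cauchy–Schwarz, the drift of $I$ is at most
$$6(\rho,T\rho)+4I^{3/4}\|GrGe_y\|_4,$$
and its quadratic variation rate is at most $16I(\rho,T\rho)$. Separating the constant mode gives $(\rho,T\rho)\lesssim(N\eta_t^3)^{-1}+\kappa_tI$.

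The entries of $GrGe_y$ are $O(\|r\|_\infty/\eta_t)$, and its $\ell^2$ norm is $O(\|r\|_\infty\eta_t^{-3/2})$. Hence
$$\|GrGe_y\|_4\lesssim\|r\|_\infty\eta_t^{-5/4}\lesssim\Lambda^{1/4}/\eta_t. \tag{6}$$
Lemmas 1 and 2 give $I\prec\Lambda$. Rows are treated by transposition.

*Entries.* We have $dr=-T^{aa}dV+T^{aa}r\,dt$. Each entry of the martingale has rate at most $L^\varepsilon\Lambda$, and so is $O_\prec(L^{\varepsilon/2}\nu_t^{1/2})$.

The pair $(a,a)$ is not resonant. Interpolation between $\ell^2$ and $\ell^\infty$ gives $\|T^{aa}\|_{p\to p}\lesssim\kappa_t^{2/p}\eta_t^{-1+2/p}$, which has a bounded time integral for fixed $p$. For non-kinetic labels this norm is simply $O(L)$. Gronwall's inequality in $\ell^p$ gives $\|r\|_\infty\prec N^{1/p}L^{\varepsilon/2}\nu_t^{1/2}$, and we take $p$ large.

The martingale part of $G_{xy}$ obeys the same bound, and its drift is $O(\|r\|_\infty/\eta_t)$. This gives the first bound in (4).

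*The equation for $T$.* Itô's formula gives $T_t=T_0+\int_0^tT^2du+\mathcal E_t$. The drift of $\mathcal E$ has entries $(G^ar^aG^a)_{xy}G^b_{yx}$, plus a symmetric term. By Schur's test its norm is $O(\|r\|_\infty\eta_t^{-2})$.

The martingale part has coefficients $(Z_{x'})_{xy}=G^a_{xx'}G^a_{x'y}G^b_{yx}$, plus a symmetric term. For a unit vector $\psi$, with $X=G^a\psi G^b$,
$$\sum_{x'}\|Z_{x'}\psi\|_2^2=\sum_{x,x'}|G^a_{xx'}|^2|X_{x'x}|^2 .$$
Suppose $|X_{x'x}|^2\le\rho_{x'}\rho'_x$. The inequality $|G_{xx'}|^2\le\nu_t^{1/2}+\nu_t^{-1/2}|G_{xx'}|^4$ and Schur's test then give
$$\sum_{x,x'}|G_{xx'}|^2|X_{x'x}|^2\le\nu_t^{1/2}\|X\|_2^2+L^\varepsilon\nu_t^{1/2}\eta_t^{-1}\|\rho\|_2\|\rho'\|_2. \tag{7}$$
Here $\|X\|_2^2\lesssim\eta_t^{-3}$. We may take $\rho_{x'}=\sum_y|G^a_{x'y}|^2|\psi_y|$, and $\rho'$ likewise, so both have norm $O(1/\eta_t)$. The adjoint coefficients are treated in the same way. Freedman's inequality yields $\|\mathcal E_t\|\prec L^\varepsilon n_t^{-1/4}/\eta_t$.

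*Stability.* Let $X=\Pi T(1-\Pi)$, $X'=(1-\Pi)T\Pi$ and $S=(1-\Pi)T(1-\Pi)$. Up to blocks of $\mathcal E$,
$$\dot X=fX+XS,\qquad \dot X'=fX'+SX',\qquad \dot S=S^2+X'X,\qquad \dot f=f^2+\operatorname{Tr}XX'.$$
Initially $X$, $X'$ and $S-\Theta$ are $O(\varsigma L)$, by Schur's test. Moreover $\exp\int_u^t(|f|+\|S\|)\lesssim\eta_u/\eta_t$. Gronwall's inequality therefore gives
$$\|X\|+\|X'\|\prec L^\varepsilon(\varsigma+n_t^{-1/4})/\eta_t.$$
Since $\int(\|S\|+\|\Theta\|)\,dt\lesssim1$, the same bound holds for $S-\Theta$.

All three conditions have improved, so with overwhelming probability the flow is not stopped. As $\varepsilon$ is arbitrary, (4) and (5) follow. ∎

### D. The pairing identity

**Proposition 4.** *For every kinetic pair,*
$$\sum_xr^a_xr^b_x=f^{ab}+f^{ab^T}+O_\prec(\chi_t/\eta_t). \tag{8}$$

*Proof.* Write $T,f$ for the pair $(a,b)$ and $T',f'$ for $(a,b^T)$. Put $U_0=\sum_xr^a_xr^b_x$ and
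$$U_1=\sum_{x,y}G^a_{xy}G^a_{yx}G^b_{xy}G^b_{yx}.$$
The Itô term of $U_0$ is $U_1$. We have $\|T^{aa}\|+\|T^{bb}\|\prec\chi_t/\eta_t$ and $\|r\|_2^2\prec1/\eta_t$. The remaining drift of $U_0$ is thus $O_\prec(\chi_t\eta_t^{-2})$, and its martingale has rate $O_\prec(\chi_t^2\eta_t^{-3})$. Initially $U_0\prec L$. Hence
$$U_0=\int_0^tU_1\,du+O_\prec(\chi_t/\eta_t).$$

The six Itô pairings in $U_1$ give
$$2\operatorname{Tr}T^3+2\operatorname{Tr}T'^3+\operatorname{Tr}(T^{aa})^2T^{bb}+\operatorname{Tr}(T^{bb})^2T^{aa}.$$
By (4), each of these matrices has Hilbert–Schmidt norm $O_\prec(1/\eta_t)$. By (5), the sum is therefore $2f^3+2f'^3+O_\prec(\chi_t\eta_t^{-3})$.

For the drift containing $r$, apply Hölder's inequality to the four entries and use the first inequality of (6). The result is $O_\prec(N^{1/4}\|r\|_\infty\eta_t^{-5/4}\eta_t^{-3/2})=O_\prec(n_t^{-1/4}\eta_t^{-3})$.

The martingale coefficients have the form $(G\Xi G)_{xx}$, where $\Xi$ is an entrywise product of three resolvents. By (4) and Lemma 2,
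$$\sum_{x,y}|G_{xy}|^6\prec N+n_t^{-1}\eta_t^{-2}\lesssim\chi_t^2\eta_t^{-2}.$$
The rate is therefore at most $C\eta_t^{-3}\|\Xi\|_2^2\prec\chi_t^2\eta_t^{-5}$. Initially $U_1\prec N$. Hence
$$U_1=2\int_0^t(f^3+f'^3)\,du+O_\prec(\chi_t\eta_t^{-2}).$$

By (5), $f=F+O_\prec(\chi_t/\eta_t)$ with $F=\int_0^tf^2du$. Since $F^2=2\int_0^tFf^2du$, it follows that $2\int_0^tf^3du=f^2+O_\prec(\chi_t\eta_t^{-2})$. The same holds for $f'$. Thus $U_1=f^2+f'^2+O_\prec(\chi_t\eta_t^{-2})$, and a second integration gives (8). ∎

## IV. Matrix elements in an energy window

Fix a *reference label*, with $s=0$ and $z_{t_*}=E'+i\eta$, where $|E'-E|\le1/L$. Let $G_l$ be the resolvent at $z_t+i(2^l-1)\eta$, for $l\ge0$ with $2^l\eta\le1$. For $P\in\{J_1,J_2,A\}$ put
$$R=\sum_l\operatorname{Im}G_l,\qquad B=R^{1/2},\qquad W=BPB,\qquad \sigma_t=(L/\eta_t)^{1/2}.$$
By the spectral theorem, $|G|\lesssim R\prec|G|$. Hence $G_l=BC_lB$ with $\|C_l\|\lesssim1$. Proposition 3 gives $R_{xx}\prec1$, and so $\|R\|_p\prec n_t^{1/p}/\eta_t$.

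Call a kinetic label $a$ *dominated* up to time $t$ if, at all times $u\le t$, it has $\eta^a_u\ge\eta_u/2$ and $G^a=BCB$ with $\|C\|\prec1$.

**Proposition 5.**

*(a) $\|W\|_{2k}\prec n_t^{1/2k}\sigma_t$ for $k=1,2,4,\dots$. In particular $\|W\|\prec\sigma_t$.*

*(b) Dominated labels satisfy $|\langle PG^a\rangle|\prec L^{-1/2}$.*

*(c) If $w_t\le L^{-\delta/10}$, the matrix $\langle PGP'G^*\rangle$, indexed by $P,P'\in\{J_1,J_2,A\}$, equals $2\mu\operatorname{diag}(D,D,D_A)+O_\prec(L^{1-c})$.*

Since $\mathsf E_\eta\lesssim\eta|G|$ at $t=t_*$, statement (a) proves part (b) of the Theorem.

*Proof. Diagonals.* Let $\mathcal M(Y)$ be the diagonal of $BYB$, and $\mathcal M^\circ(Y)$ the same vector with its mean subtracted. Interpolation between $p=1$ and $p=\infty$ gives
$$\|\mathcal M(Y)\|_p\prec\eta_t^{-1/p}\|Y\|_p. \tag{9}$$

Let $\psi$ be a unit vector of mean zero. By (5), $\operatorname{Tr}(\psi^*\operatorname{Im}G\,\psi\operatorname{Im}G)\prec\chi_t/\eta_t$. Split $|G|$ spectrally at $|G|=1/(Q\eta_t)$, where $Q\ge1$. One part is at most $Q\operatorname{Im}G$, and the other has norm at most $1/(Q\eta_t)$. Therefore
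$$\|B\psi B\|_2^2\prec(Q^2\chi_t+Q^{-1})/\eta_t.$$
Optimizing over $Q$ and taking adjoints gives the first bound below. Interpolation with (9) gives the second, for $1<p<\infty$:
$$\|\mathcal M^\circ(Y)\|_2^2\prec\chi_t^{1/3}\eta_t^{-1}\|Y\|_2^2,\qquad \|\mathcal M^\circ(Y)\|_p\prec\chi_t^{c_p}\eta_t^{-1/p}\|Y\|_p. \tag{10}$$

*The flow of $I_k=\operatorname{Tr}(RP)^{2k}=\|W\|_{2k}^{2k}$.* Below, $C$ and $C'$ denote matrices $C_l$ or their adjoints. There are only polylogarithmically many terms.

The drift of $R$ is $BZB$, with $\|Z\|\lesssim\sum_l\|r^l\|_\infty\|G_l\|\prec\chi_t^{1/2}/\eta_t$. It contributes $O_\prec(\chi_t^{1/2}I_k/\eta_t)$ to the drift of $I_k$.

The martingale coefficients are $\mathcal M(CW^{2k}C)_x$. Separating their mean and using (10), the rate is $O_\prec((n_t^{-1}+\chi_t^{1/3})I_k^2/\eta_t)$.

The Itô terms are
$$\sum_x\mathcal M(CW^jC')_x\,\mathcal M(C'W^{2k-j}C)_x,\qquad 1\le j\le k.$$
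By (10) with $p=2k/j$ and its conjugate exponent, their mean-zero parts are $O_\prec(\chi_t^{c_k}I_k/\eta_t)$. Their constant parts are bounded by
$$\Phi_j=N^{-1}\big|\operatorname{Tr}(RCW^jC')\operatorname{Tr}(RC'W^{2k-j}C)\big|.$$

While $w_t\ge L^{-\varepsilon'}$, the trivial bound $\|W\|_{2k}\lesssim\|R\|_{2k}$ gives $I_k\prec\Lambda:=L^{k\varepsilon'}n_t\sigma_t^{2k}$. Afterwards $\chi_t$ is a negative power of $L$, so the terms linear in $I_k$ define an admissible $\kappa_t$ in Lemma 1. As $\varepsilon'$ is arbitrary, it remains only to bound $\Phi_j$.

*The case $k=1$, and (b).* Stop when $I_1$ reaches $L^\varepsilon NL$, where $\varepsilon'<\varepsilon\ll\delta$. For a dominated label,
$$d\langle PG^a\rangle=-N^{-1}\sum_x(G^aPG^a)_{xx}\,(dV_x-r^a_x\,dt).$$
By (9), the vector of coefficients $(G^aPG^a)_{xx}$ has squared norm $O_\prec(L^\varepsilon NL/\eta_t)$. So the rate is $O_\prec(L^{\varepsilon-1}/\eta_t)$ and the drift is $O_\prec(L^{(\varepsilon-1)/2}/\eta_t)$. With Lemma 2(a), this gives $|\langle PG^a\rangle|\prec L^{(\varepsilon-1)/2}$.

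Now $\Phi_1=N|\langle G_lPG_{l'}\rangle|^2$, where either resolvent may be replaced by its adjoint. If $2^l\eta$ or $2^{l'}\eta$ exceeds $\mu t_*$, Cauchy–Schwarz and (3) give $|\langle G_lPG_{l'}\rangle|\prec\sigma_t$.

Otherwise this trace is a difference quotient of $z\mapsto\langle PG(z)\rangle$. All points within $\eta_t/2$ of the vertical segment joining the two heights belong to dominated labels. Cauchy's estimate bounds the quotient by $O_\prec(L^{(\varepsilon-1)/2}/\eta_t)$, which is again $O_\prec(\sigma_t)$.

Thus $\Phi_1\prec NL/\eta_t$, and Lemma 1 gives $I_1\prec L^{\varepsilon'}NL$. This closes the stopping argument, and proves (b) and the case $k=1$.

*The case $k\ge2$.* Use the induction hypothesis for $\|W\|_k$. Hölder's inequality bounds the two traces in $\Phi_j$ by
$$O_\prec\big(n_t\sigma_t^j/\eta_t\big)\quad\text{and}\quad O_\prec\big(n_t^{j/2k}I_k^{1-j/2k}/\eta_t\big).$$
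So $\Phi_j\prec\eta_t^{-1}\Lambda^{j/2k}I_k^{1-j/2k}$, and Lemma 1 proves (a).

*Proof of (c).* Let $h(P,P')=\langle PGP'G^*\rangle$. Its Itô term is
$$N^{-1}\sum_x(G^*PG)_{xx}(GP'G^*)_{xx}. \tag{11}$$
Its martingale and $r$-terms have the form $N^{-1}\sum_xY_{xx}(dV_x-r_xdt)$, where $Y=GP'G^*PG$ or a similar product.

We first go up to the time $t_1$ at which $w_{t_1}=L^{-\delta/10}$. The vector $\psi_x=(GJ_iG^*)_{xx}$ obeys $\dot\psi=T^{aa^*}\psi$, up to a martingale and an $r$-term. Apply (7) with $X=GJ_iG^*$ and $\rho=\rho'=C/\eta_t$. The accumulated error then has $\ell^2$ norm $O_\prec(N^{1/2}n_t^{-1/4}/\eta_t)$. Initially $\psi_x=\operatorname{Im}\langle J_iM\rangle/\eta_0\prec L^{1/2}$. Gronwall's inequality, with growth factor $\eta_u/\eta_t$, gives
$$\|\psi\|_2\prec N^{1/2}n_t^{-1/4}/\eta_t.$$
The same holds with $G$ and $G^*$ exchanged. Hence $h(A,J_i)$ and $h(J_i,A)$ are $O_\prec(L^{1-c})$ at $t_1$.

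Since $|Y_{xx}|\lesssim\eta_t^{-2}$, (11) also shows that $h(J_i,J_j)$ has moved by only $O_\prec(L^{1-c})$. By Lemma 2(b), its initial value is $2\mu D\delta_{ij}+O(L^{1-c})$.

By (5), $h(A,A)=N^{-1}(\alpha,\Theta_{t_1}\alpha)+O_\prec(L^{1-c})$. The eigenvalue of $\hat T$ in mode $j$ is $b_j/t_*+O(L^{1-c})$, so this equals $2\mu D_A+O_\prec(L^{1-c})$.

After $t_1$ we use (a), (b), (9) and (10). The constant part of (11) is $O_\prec(L/n_t\eta_t)$, and the rest is $O_\prec(\chi_t^{1/3}L/\eta_t)$. The $r$-terms are $O_\prec(n_t^{-1/2}L/\eta_t)$. The martingale rate is $O_\prec(L^2/n_t\eta_t)$. All these contribute $O_\prec(L^{1-c})$ to $h$. ∎

## V. Parametric statistics

Consider a resonant pair, with $a$ in the upper half-plane, such that
$$|\operatorname{Im}z_{t_*}|=\eta,\qquad |\operatorname{Re}z_{t_*}-E|\lesssim L^\varepsilon\eta,\qquad |\theta^a-\theta^b|\lesssim\sqrt{L\eta},\qquad |s|\lesssim\sqrt{\eta/L}.$$
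Then $Y=K^a-K^b=s_1J_1+s_2J_2+s_3A+O(\eta/L)$, with $|s_i|\lesssim\sqrt{\eta/L}$. Put $\omega_t=z_t^a-z_t^b$ and $\Gamma=D(s_1^2+s_2^2)+D_As_3^2$.

**Proposition 6.** *There is $\delta_1>0$ such that, for $\varepsilon\le\delta_1/2$ and $\eta_t\le L^{\delta_1}\eta$,*
$$f^{ab}_t=F_t+O_\prec(L^{-c}/\eta),\qquad F_t=\frac{2i\mu}{\omega_t+i\Gamma}. \tag{12}$$

*Proof.* Let $Q=L^{\delta_1}$, and define $t_2$ by $\eta_{t_2}=Q\eta$. Take the reference label with flux $\theta^a$ and $E'=E$. For $t\le t_2$, Proposition 5(a) and a Neumann series show that $G^a-G$ and $G^b-G^*$ have the form $BCB$, with $\|C\|\prec Q^{-1/2}$. In particular $a$ and $b$ are dominated.

Two uses of the resolvent identity give
$$\omega_t^2f=\omega_t\langle G^a-G^b\rangle+\langle Y(G^a-G^b)\rangle+\langle YG^bYG^a\rangle.$$
We evaluate the three terms at $t_2$, writing $n=N\eta$.

- By Proposition 3, the first is $2i\mu\omega_t+O_\prec(Q\eta\,n^{-1/2})$.
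- By Proposition 5(b), the second is $O_\prec(\eta\,n^{-1/2})$.
- By Proposition 5(a) and (c), the third is $2\mu\Gamma+O_\prec(\eta Q^{-1/2}+\eta L^{-c})$.

Since $|\omega_{t_2}|\asymp Q\eta$, we get $|f-F|\prec Q^{-5/2}/\eta$ at $t_2$ when $\delta_1$ is small.

Now $\dot\omega=-2i\mu$, so $\dot F=F^2$. Both $|f|$ and $|F|$ are at most $(\mu+L^{-c})/\eta_t$. By (5) and Gronwall's inequality, errors grow by at most a factor $CQ^2$ after $t_2$. Hence $|f-F|\prec(Q^{-1/2}+Q^2\chi_t)/\eta$. Here $\chi_t\lesssim L^{-\delta/4}$, so taking $\delta_1\le\delta/10$ small proves (12). ∎

## VI. Distributions

We now prove part (a) of the Theorem. Take labels with $s=0$, with a flux as in Sec. II, and with $z_{t_*}=x'\pm i\eta$, where $|x'-E|\le L^\varepsilon\eta$. For $P\in\{1,J_1,J_2,A\}$, the trace $X=\operatorname{Tr}PG$ satisfies
$$dX=-\sum_x(GPG)_{xx}\,(dV_x-r_x\,dt). \tag{13}$$
For $P=1$ we redefine $\sigma_t=1/\eta_t$. Write $\sigma=\sigma_{t_*}$, and $\sigma'$ for the same quantity for a second observable $P'$.

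**Finite differences.** Let $r^s$ refer to $K+sP$. For $P=1$ this is a shift of $\zeta$. By Proposition 5(a), $s\mapsto r^s_x$ is analytic and $O_\prec(1)$ on $|s|\le L^{-\varepsilon/2}/\sigma_t$.

Let $c_0',\dots,c'_{l_0}$ be the weights of the one-sided formula for the first derivative that is exact in degree $l_0$. For $L^{-3}\le h\le L^{-\varepsilon}/\sigma_t$, and $l_0$ large depending on $\varepsilon$,
$$(GPG)_{xx}=-\partial_sr_x^s\big|_{s=0}=-h^{-1}\sum_{l=0}^{l_0}c'_l\,r_x^{lh}+O_\prec(L^{-20}). \tag{14}$$
Only admissible labels with real $s$ occur on the right.

**Early times.** Choose $\varepsilon\ll\delta_2\ll\min(c,\delta_1)$, with $c$ as in (12), and define $t_3$ by $\eta_{t_3}=L^{\delta_2}\eta$. By (14) and Proposition 3, $(GPG)_{xx}\prec L^\varepsilon\sigma_tn_t^{-1/2}$. Up to $t_3$, the drift in (13) therefore contributes $O_\prec(L^{\varepsilon-\delta_2/2}\sigma)$. The covariation of two such martingales is $O_\prec(L^{2\varepsilon-\delta_2}\sigma\sigma')$.

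**Late times.** After $t_3$, take $h=L^{-\varepsilon}/\sigma$ in (14) and insert (8). The drift involves only labels in the same half-plane, which are not resonant. It contributes $O_\prec(L^{-c}\sigma)$. For the same reason, traces in the same half-plane have negligible covariation.

For opposite half-planes, (8), (12) and (14) give the covariation rate
$$\partial_s\partial_{s'}\big[F^-_t+(\tfrac2\beta-1)F_t^+\big]+O_\prec(L^{2\varepsilon-c}\sigma\sigma'/\eta).$$
Here $F^-$ and $F^+$ belong to $(a,b)$ and $(a,b^T)$, and the latter pair is resonant exactly when $\beta=1$. We have converted finite differences of $F^\mp$ back into derivatives. This is legitimate because $F^\mp$ is analytic and $O(1/\eta)$ for $|s|\le c/\sigma$ and $|s'|\le c/\sigma'$.

Now integrate, using $F\,dt=-d\log(\omega_t+i\Gamma)$. The boundary term at $t_3$ is $O(L^{-\delta_2}\sigma\sigma')$. The total covariation is
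$$-\partial_s\partial_{s'}\big[\log(\omega+i\Gamma^-)+(\tfrac2\beta-1)\log(\omega+i\Gamma^+)\big]+O_\prec(L^{-c}\sigma\sigma'), \tag{15}$$
where $\omega=\omega_{t_*}$. Adding $sP$ amounts to shifting the corresponding coordinate $y_i$ by $s/\eta$, $s\sqrt{D/\eta}$ or $s\sqrt{D_A/\eta}$. In these coordinates
$$\Gamma^\mp=\eta\big[\,|\mathbf y\mp\mathbf y'|^2+(y_3-y_3')^2\big].$$

**Gaussian smoothing.** Cauchy's formula gives
$$d_P(E',\theta)=\frac1{2\pi i}\Big[\int_{\mathbb R+i\eta}-\int_{\mathbb R-i\eta}\Big]\delta_\eta(E'-z)\,X(z)\,dz .$$
The region $|\operatorname{Re}z-E|>L^\varepsilon\eta$ is negligible, and $\delta_\eta$ has bounded $L^1$ norm on both lines. Each normalized density is thus a deterministic term, plus a continuous martingale, plus $O_\prec(L^{-c})$.

To evaluate the covariations, insert into (15)
$$-\log(\omega+i\Gamma)=\int_0^\infty\big(e^{i\omega u-\Gamma u}-e^{-u}\big)\frac{du}u+\text{const},\qquad \int\delta_\eta(E'-z)e^{izu}dz=e^{iE'u-\eta^2u^2/2}.$$
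The two mixed products of contours are complex conjugates, and each carries a factor $1/4\pi^2$. Rescaling $u\to u/\eta$ gives $\partial_{y_i}\partial_{y'_j}\mathcal K+O_\prec(L^{-c})$.

The covariations therefore converge to deterministic limits, and the martingale central limit theorem gives joint Gaussianity. They are bounded outside an event of superpolynomially small probability, and on that event the densities are at most a power of $L$. Hence all moments converge, and the deterministic term may be replaced by the mean. ∎

## VII. The GOE to GUE transition

We evaluate (2) at equal energies and $\theta_*=0$, for fluxes $\phi,\phi'$ in the first direction. Put
$$\lambda=\frac{2D}{L^2},\qquad z_\mp=\frac{\pi^2\lambda}{\eta}\Big(\frac{\phi\mp\phi'}{\phi_0}\Big)^2,\qquad k(z)=e^{z^2}\operatorname{erfc}z .$$
The formulae below hold for bounded $z_\mp$, with errors $o(1)$ inside the braces. Setting $\phi=\phi'$ gives the transition from GOE to GUE. For $\beta=2$ the $z_+$ terms are absent, which gives the parametric correlators of [1].

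### A. Density of states

$$K_d=\frac1{4\pi^2\eta^2}\Big\{2-\sqrt\pi\,z_-k(z_-)-\sqrt\pi\,z_+k(z_+)\Big\}.$$
Here $1-\sqrt\pi\,z_+k(z_+)$ is the part that is absent for $\beta=2$.

### B. Density of level velocities

For derivatives with respect to $\phi/\phi_0$,
$$K_v=\frac\lambda\eta\big\{k_v(z_-)-k_v(z_+)\big\},\qquad k_v(z)=\sqrt\pi\,(1+4z^2)k(z)-4z .$$
At $\phi=\phi'$ the last term enters as $+4z_+$. It is printed with the opposite sign in the crossover formula of [1].

Equation (1) gives $\lambda/\Delta=\langle v_1^2\rangle_F/\pi t_*$. In the middle of the energy window of [1], $\langle v_1^2\rangle_F\approx2$. Their two disorder strengths have variances $0.48$ and $0.24$, which gives $\lambda/\Delta\approx1.3$ and $2.6$. The values fitted there are $1.21$ and $2.5$. This comparison is only indicative, since those samples are small and their disorder is uniform.

### C. Density of matrix elements

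$$K_m=\frac{\sigma_{\rm off}^2}{2\sqrt\pi\,\eta\Delta}\big\{k(z_-)+k(z_+)\big\},\qquad \sigma^2_{\rm off}=\frac{D_A\Delta}\pi .$$
For large $\gamma$, $D_A$ approaches the diffusive expression $\sum_j|\alpha_j|^2/(D|2\pi j/L|^2)$. The field $\xi_3$ is asymptotically independent of the other densities, because $\mathcal K$ is even in $y_3-y_3'$.

## VIII. Conclusions

First, the universal terms of the three smoothed correlators of [1] hold in the two-dimensional Anderson model for $g^\delta\lesssim\eta/\Delta\lesssim g^{1-\delta}$. The Theorem also gives unequal energies, two different fluxes within the crossover, all cross-correlations and all higher moments.

Second, the constants fitted in [1] are given by (1). They are independent of the flux to leading order, so in this regime any flux dependence is a finite-size correction.

Third, the limit law does not involve $\gamma$. By a diagonal argument, the convergence in distribution persists when the ratio of size to mean free path diverges sufficiently slowly.

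We have not treated broadenings of order $\Delta$, or of order $g\Delta$, where the non-universal terms of [1] matter. Nor have we treated non-Gaussian disorder, or sizes that exceed the mean free path by a power of $L$.

## References

[1] V. Uski, B. Mehlig, R. A. Römer and M. Schreiber, arXiv:cond-mat/9811258.

[2] B. L. Altshuler and B. I. Shklovskii, Sov. Phys. JETP **64**, 127 (1986).

[3] A. Szafer and B. L. Altshuler, Phys. Rev. Lett. **70**, 587 (1993); B. D. Simons and B. L. Altshuler, *ibid.* **70**, 4063 (1993).

[4] M. V. Berry and J. P. Keating, J. Phys. A **27**, 6167 (1994).

[5] M. Wilkinson and P. N. Walker, J. Phys. A **28**, 6143 (1995); B. Eckhardt *et al.*, Phys. Rev. E **52**, 5893 (1995).

[6] N. Taniguchi, A. Hashimoto, B. D. Simons and B. L. Altshuler, arXiv:cond-mat/9404026.

[7] L. Erdős and A. Knowles, Commun. Math. Phys. **333**, 1365 (2015); Ann. Henri Poincaré **16**, 709 (2015).

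[8] G. Cipolloni, L. Erdős and D. Schröder, arXiv:2012.13218.

[9] J. Moy, arXiv:2408.02808; arXiv:2610.09869.

[10] A. Black, R. Drogin and F. Hernández, arXiv:2506.06468.

[11] OpenAI, *Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three*, preprint (2026).

[12] F. Yang and J. Yin, arXiv:2612.36895.

[13] P. von Soosten and S. Warzel, Lett. Math. Phys. **109**, 905 (2019).

[14] H.-T. Yau and J. Yin, arXiv:2501.01718; X. Lai and F. Yang, arXiv:2609.24426.

[15] E. Bacry, S. Gaïffas and J.-F. Muzy, arXiv:1412.7705; T. Maître, arXiv:2505.07389.
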